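\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\G}{\mathbf{G}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Coin}{\mathrm{Coin}}
\newcommand{\Walk}{\mathrm{Walk}}
\newcommand{\Reveal}{\mathrm{Reveal}}

\title{Perfect simulation of point processes, loss networks and\\ Ising models whenever the susceptibility is finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when finite windows of an infinite-volume Gibbs measure can be simulated exactly, at a mean cost proportional to the size of the window, by an algorithm that learns the birth rates only through acceptance tests. The models are those for which Ferrari, Fern\'andez and Garcia built their clan of ancestors. The necessary and sufficient condition is that the truncated pair correlation be integrable, uniformly over boundary conditions and smaller activities. Neither monotonicity, nor slow volume growth, nor bounded grains are required. For repulsive pair interactions the criterion $\alpha<1$ of those authors becomes $\alpha<e$, and $e$ is optimal. The hard-core and Ising models on graphs of bounded degree can be sampled in constant mean time per site up to the tree uniqueness threshold. One-dimensional loss networks with square-integrable calls can be sampled at every rate. The algorithm recurses towards lower activities, using unbiased estimates of signed influences. We also show that user-impatience bias cannot be avoided in this class of algorithms.
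\end{abstract}

\section{Introduction}

A perfect simulation of a window of an infinite system must stop after finitely many steps, although every part of the system has some effect on the window. Ferrari, Fern\'andez and Garcia (2002), FFG in what follows, showed how to achieve this for invariant measures of spatial birth-and-death processes. In their setting an individual $\ga$ (a grain, a call, a contour) is proposed at rate $\nu(d\ga)$, is accepted with a probability $M(\ga|\xi)$ that depends on the current configuration $\xi$, and dies at rate one. They trace back in time all proposals that could affect the window, the \emph{clan of ancestors}, and then run the acceptance tests forwards. Their main theorem yields an exact sample when the clans are finite. They verify finiteness when
\begin{equation}\label{ffg}
\alpha_q:=\sup_\ga\frac1{q(\ga)}\int I(\ga,\theta)\,q(\theta)\,\nu(d\theta)<1
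\end{equation}
for some weight $q\ge1$, where $I(\ga,\theta)$ indicates that $\theta$ can affect the acceptance of $\ga$. This condition counts ancestors regardless of their actual influence, and it confines the method to low densities.

Later algorithms fall into two groups. Those in the first group assume strong spatial mixing, bounded range, and a volume growth slower than the mixing rate. They include the codings of Spinka (2020) and the samplers of Feng, Guo and Yin (2022) and Anand and Jerrum (2022) for spin systems. Anand, G\"obel, Pappik and Perkins (2023) gave such a sampler for repulsive point processes in finite boxes of $\R^d$. The mixing it needs is available from Michelen and Perkins (2021) and, in a much larger range, from G\"obel et al.\ (2026).

The algorithms in the second group make no growth assumption, but stop short of the phase transition. For the hard-core model on graphs of maximum degree $\Delta$, a single site can be sampled in constant mean time when the activity is below $1/(\Delta-1)$ (Anand and Jerrum, 2022). Uniqueness holds up to
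\[
\la_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^{\Delta}\sim e/\Delta
\]
(Weitz, 2006). For the Ising model, Liu, Wang and Yin (2025) cover $|e^{2\beta}-1|\le1/(2\Delta)$, about a quarter of the uniqueness interval. Reaching the thresholds is left open by Chen, Chen, Liu and Zhang (2026) for the first model and by Liu, Wang and Yin for the second. For polymers, the sampler of Blanca, Cannon and Perkins (2022) requires exponentially small weights.

In this paper we replace \eqref{ffg} by a condition that is both necessary and sufficient. The main points are the following.
\begin{itemize}
\item Perfect simulation by acceptance tests at linear mean cost is possible \emph{if and only if} a uniform susceptibility $\chi$ is finite (Theorem \ref{main}). The interaction may be attractive or many-body, and the volume may grow exponentially. The sizes of the individuals need only a first moment.
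\item For repulsive pair interactions, contours and random clusters included, $\alpha_q<e$ suffices. No larger constant does.
\item The hard-core and Ising models are covered up to the tree threshold on all graphs of bounded degree, which settles the two questions above. The Ising ferromagnet on a transitive graph is covered for all $\beta<\beta_c$.
\item One-dimensional loss networks are covered at every rate and capacity, if the length of the calls has a finite second moment.
\end{itemize}

Where the clan goes back in time, our algorithm goes back in activity. The logarithm of the mean acceptance probability of $\ga$ is an integral, over lower activities, of the influence of $\ga$ on the other individuals. This influence has a sign. We estimate it without bias by a short random walk, which calls the same algorithm at the lower activity. The mean number of calls then obeys a Volterra inequality, so it is finite however large the branching number is. Finite susceptibility serves to keep the walk short.

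Several ingredients are borrowed. The birth process of Section \ref{sec:local} is the Poisson version of the F\"ollmer process (see Klartag and Lehec, 2019), known for spin systems as negative-fields localization (Chen and Eldan, 2022). The passage from a coupling to decay of influence follows Chen, Feng, Guo, Zhang and Zou (2025). The walk is a signed form of the recursive coupling of Goldberg, Martin and Paterson (2005). Exponentials of integrals are simulated as in Beskos and Roberts (2005), and probabilities are amplified by the Bernoulli factory of Huber (2016); such factories also appear in Anand et al.\ (2023). The necessity of $\chi<\infty$ parallels the theorem of van den Berg and Steif (1999) on the coding volume of the critical Ising model.

Section \ref{sec:pp} introduces the models. Section \ref{sec:local} states the main theorem, and Section \ref{sec:crit} gives explicit criteria. The algorithm is described in Section \ref{sec:alg}, and user impatience is discussed in Section \ref{sec:err}. The longer proofs are in the Appendix.

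\section{Point processes}\label{sec:pp}

Let $V$ be a countable graph with degrees at most $\Delta$, whose vertices we call \emph{cells}. Let $\G$ be a standard Borel space of \emph{individuals}, with a measure $\nu$. Each individual has a \emph{support} $\bar\ga$, a nonempty finite connected set of cells that depends measurably on $\ga$. Its \emph{size} $|\ga|$ is the number of these cells. For $W\subset V$, let $\G_W$ be the set of individuals whose support meets $W$, and $\G^W$ the set of those whose support is contained in $W$. We assume throughout that there are numbers $n_\ell$ with
\begin{equation}\label{H}
\sup_{v\in V}\nu\{\ga\in\G_v:|\ga|=\ell\}\le n_\ell,\qquad A:=\sum_{\ell\ge1}\ell\,n_\ell<\infty .
\end{equation}
We may take $A\ge1$, and we put $\eps(L)=\sum_{\ell>L}\ell n_\ell$. In a translation-invariant model, \eqref{H} just says that $\int_{\G_v}|\ga|\,\nu(d\ga)<\infty$.

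A \emph{configuration} is a counting measure $\xi$ on $\G$ that is finite on every $\G_v$. We write $\xi+\ga$ for $\xi+\delta_\ga$, and $\|\xi\|$ for the total size of the members of $\xi$. An \emph{interaction} is a measurable function $M(\ga|\xi)\in[0,1]$ with two properties. It depends on $\xi$ only through its restriction to $\G_{\bar\ga}$. And there is a weight $\Psi$ on finite configurations such that
\[
\Psi(0)=1,\qquad \Psi(\xi+\ga)=M(\ga|\xi)\,\Psi(\xi).
\]
A configuration is \emph{allowed} if all its finite subconfigurations have positive weight. For allowed $\xi$ and finite $\eta$, put $\Psi(\eta|\xi)=\Psi(\xi'+\eta)/\Psi(\xi')$, where $\xi'$ consists of the members of $\xi$ whose supports meet those of $\eta$.

\paragraph*{Germ-grain processes and loss networks}
In $\R^d$ the cells are unit cubes, adjacent when they touch, and the support of a connected grain is the set of cubes that it meets. This includes the area-interaction processes, attractive or repulsive. In the one-dimensional loss network, calls are intervals whose left ends have intensity $\kappa\,dx$ and whose lengths are independent copies of a variable $Y$. A call is accepted if it does not push the load above a fixed capacity. Here \eqref{H} means $\E Y^2<\infty$.

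\paragraph*{Repulsive pair interactions}
These are given by $M(\ga|\xi)=\prod_{\theta\in\xi}(1-f(\ga,\theta))$, where $f$ is symmetric, takes values in $[0,1]$, and vanishes for disjoint supports. Hard spheres and the repulsive Strauss process are examples. So are Peierls contours and the animals of the random cluster model, for which $f=I$.

\paragraph*{Hard-core and Ising models}
Let $\G=V$, and let the support of a site be its closed neighbourhood. The lattice gas with activity $\la$ and pair weight $g\ge0$ is given by
\[
\nu(v)=\la\bar g^{\,\Delta},\qquad M(v|\xi)=\bar g^{\,-\Delta}\,\one\{\xi(v)=0\}\,g^{\#\{w\sim v:\ \xi(w)>0\}},\qquad \bar g=\max(g,1).
\]
The hard-core model is the case $g=0$. The Ising model with coupling $\beta\in\R$ and field $h$ has $g=e^{4\beta}$ and activities $e^{2h-2\beta\deg v}$. Site-dependent activities are covered by the next definition.

\paragraph*{States and Gibbs measures}
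A \emph{state} is a pair $\si=(a,\xi)$, formed by a measurable activity $a:\G\to[0,1]$ and an allowed boundary condition $\xi$. We write $\si+\ga=(a,\xi+\ga)$. The state is \emph{finite} if $a$ vanishes outside $\G^\Lambda$ for some finite $\Lambda$. In that case let
\[
Z(\si)=\sum_{n\ge0}\frac1{n!}\int\Psi(\ga_1+\dots+\ga_n|\xi)\prod_{i=1}^n a(\ga_i)\,\nu(d\ga_i),
\]
and let $\mu_\si$ be the law of $\eta=\ga_1+\dots+\ga_n$ under the normalized measure. For a general state put $a^\Lambda=a\one_{\G^\Lambda}$. A \emph{Gibbs measure} for $\si$ is the law of a configuration $\eta$ such that $\xi+\eta$ is allowed and, for every finite $\Lambda$, given the part $\eta'$ of $\eta$ outside $\G^\Lambda$, the rest has law $\mu_{(a^\Lambda,\xi+\eta')}$. The measures considered by FFG correspond to $\si=(1,0)$.

\paragraph*{Susceptibility}
In a finite state, the mean acceptance probability of $\ga$ is
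\[
p_\si(\ga)=\int M(\ga|\xi+\eta)\,\mu_\si(d\eta)=M(\ga|\xi)\,\frac{Z(\si+\ga)}{Z(\si)} .
\]
It vanishes exactly when $\xi+\ga$ is not allowed. The \emph{influence} of $\ga$ on $\theta$ and the \emph{truncated pair correlation} are
\[
J_\si(\ga,\theta)=p_{\si+\ga}(\theta)-p_\si(\theta),\qquad u_\si(\ga,\theta)=p_\si(\ga)\,J_\si(\ga,\theta).
\]
Both are set to zero if $\xi+\ga$ is not allowed. The function $u_\si$ is symmetric, because $p_\si(\ga)p_{\si+\ga}(\theta)=\Psi(\ga+\theta|\xi)Z(\si+\ga+\theta)/Z(\si)$. Along a Lipschitz path of activities $a_t$ that vanish outside a fixed $\G^\Lambda$, termwise differentiation gives
\begin{equation}\label{der}
\frac{d}{dt}\log Z(a_t,\xi)=\int p_{(a_t,\xi)}\,\dot a_t\,d\nu,\qquad
\frac{d}{dt}\,p_{(a_t,\xi)}(\ga)=\int u_{(a_t,\xi)}(\ga,\theta)\,\dot a_t(\theta)\,\nu(d\theta).
\end{equation}
The \emph{susceptibility} is
\begin{equation}\label{chi}
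\chi=\sup_{\si\text{ finite}}\ \sup_\ga\ \frac1{|\ga|}\int|u_\si(\ga,\theta)|\,|\theta|\,\nu(d\theta).
\end{equation}

\section{Local schemes and birth processes}\label{sec:local}

\subsection{The main theorem}

Fix a state $\si=(a,\xi)$. In a \emph{test}, an algorithm submits an individual $\ga$ and a finite configuration $\eta$. It receives a fresh Bernoulli variable with mean
\[
M_\si(\ga|\eta)=a(\ga)\,M(\ga|\xi+\eta).
\]
A \emph{local scheme} is a randomized algorithm that takes a finite window $W\subset V$ and learns about $\si$ only through tests. It may depend on $\nu$ and $M$ in any way. Its \emph{cost} is the sum of the sizes of the tested individuals. The FFG algorithm is a local scheme, with one test for each member of the clan. If \eqref{ffg} holds with $q(\ga)=|\ga|$, its mean cost is at most $A|W|/(1-\alpha_q)$ in every state.

For upper bounds we count all the work. The \emph{running time} charges $\ell$ for testing an individual of size $\ell$, and for drawing one from the subprobability $\nu/n_\ell$ on $\{\ga\in\G_v:|\ga|=\ell\}$. It charges one unit for a uniform random number, for an operation on real numbers or on the sequence $(n_\ell)$, and for an access to a cell.

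\begin{thm}\label{main}
Under \eqref{H}, the following are equivalent.
\begin{itemize}
\item[(i)] $\chi<\infty$.
\item[(ii)] There are a local scheme and a constant $C$ such that, for every finite state $\si$ and finite window $W$, the mean cost is at most $C|W|$ and the output is distributed as the restriction of $\mu_\si$ to $\G_W$.
\end{itemize}
Any constant in (ii) satisfies $C\ge\chi$. If $\chi<\infty$, then every state has exactly one Gibbs measure, and the scheme of Section \ref{sec:alg} samples its restriction to $\G_W$ in mean running time at most $C|W|$. This constant depends only on $\Delta$, $(n_\ell)$ and an upper bound for $\chi$, and the scheme uses $M$ only through that bound and the tests.
\end{thm}

The proof is in the Appendix. It rests on the three lemmas below.

\subsection{Revealing a window}

Let $\si=(a,\xi)$ be finite and $W\subset V$. For $t\in[0,1]$ put $a_t=\min(a,1-t)$ on $\G_W$ and $a_t=a$ elsewhere, so that
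\[
e_t(\theta):=-\dot a_t(\theta)=\one\{\theta\in\G_W,\ a(\theta)>1-t\}.
\]
To \emph{reveal $W$ in the state $\si$} is to run the pure birth process $\eta_t$, with $\eta_0=0$, whose rate is
\[
e_t(\theta)\,p_{\si_t}(\theta)\,\nu(d\theta),\qquad \si_t=(a_t,\xi+\eta_t).
\]

\begin{lem}\label{reveal}
Adding to $\eta_1$ a configuration drawn from $\mu_{\si_1}$ gives a sample of $\mu_\si$. In particular, $\eta_1$ is distributed as the restriction of $\mu_\si$ to $\G_W$, and $p_\si(\theta)=\E\,p_{\si_1}(\theta)$.
\end{lem}

\begin{proof}
The quantity $Y_t=\Psi(\eta_t|\xi)Z(\si_t)/Z(\si)$ starts from $1$. By \eqref{der}, its logarithmic derivative between births is minus the total birth rate. At a birth of $\theta$ it is multiplied by $p_{\si_{t-}}(\theta)$. Hence the density of a history of births $(\theta_i,t_i)$ is $Y_1\prod_ie_{t_i}(\theta_i)$. Integrate out the times, using $\int_0^1e_t\,dt=a\one_{\G_W}$, and multiply by the density $\Psi(\cdot|\xi+\eta_1)/Z(\si_1)$ of $\mu_{\si_1}$. The result is the density of $\mu_\si$.
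\end{proof}

\subsection{Propagation of influences}

For $j\ge1$, let $S_j(\ga)$ be the set of individuals having a cell at distance exactly $j$ from $\bar\ga$. Supports are connected, so every other individual is either \emph{inner} or \emph{outer}: its cells are all at distance less than $j$, or all at distance greater than $j$. If $a=0$ on $S_j(\ga)$, then $\mu_{(a,\xi)}$ is a product over these two classes, and adding $\ga$ changes only the inner factor. Therefore
\begin{equation}\label{screen}
J_{(a,\xi)}(\ga,\theta)=0\quad\text{if $a=0$ on $S_j(\ga)$ and $\theta$ is outer.}
\end{equation}

\begin{lem}\label{decay}
Suppose that $\chi<\infty$, and let $K=A(1+2\chi)$. There is $r\ge1$, depending only on $(n_\ell)$ and an upper bound for $K$, such that for all finite $\si$ and all $\ga$,
\[
\text{(i)}\ \int|J_\si(\ga,\theta)|\,|\theta|\,\nu(d\theta)\le K|\ga|,\qquad
\text{(ii)}\ \int_{S_r(\ga)}|J_\si(\ga,\theta)|\,|\theta|\,\nu(d\theta)\le\frac{|\ga|}8 .
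\]
\end{lem}

This is proved in the Appendix. Given $r$, let $\partial\ga$ and $B\ga$ be the sets of cells at distance exactly $r$ and at most $r$ from $\bar\ga$. Both have at most $b|\ga|$ cells, where $b=1+\Delta+\dots+\Delta^r$.

\begin{lem}\label{ident}
Let $\si+\ga$ be a finite state. Let $\eta_t$ reveal $\partial\ga$ in the state $\si+\ga$, and put $\si_t=(a_t,\xi+\eta_t)$, without $\ga$. Then
\begin{equation}\label{renew}
J_\si(\ga,\theta)=\E\,J_{\si_1}(\ga,\theta)+\int_0^1dt\ \E\int e_t(\om)\,J_{\si_t}(\ga,\om)\,J_{\si_t}(\om,\theta)\,\nu(d\om).
\end{equation}
The first term on the right vanishes unless $\theta\in\G_{B\ga}$.
\end{lem}

\begin{proof}
Follow the process $p_{\si_t}(\theta)$. By \eqref{der} and the symmetry of $u$, its derivative between births is $-\int e_t(\om)p_{\si_t}(\om)J_{\si_t}(\om,\theta)\nu(d\om)$. It jumps by $J_{\si_t}(\om,\theta)$ at rate $e_t(\om)p_{\si_t+\ga}(\om)\nu(d\om)$. So the last term of \eqref{renew} equals $\E p_{\si_1}(\theta)-p_\si(\theta)$. By Lemma \ref{reveal}, the first term equals $p_{\si+\ga}(\theta)-\E p_{\si_1}(\theta)$. The last assertion is \eqref{screen}.
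\end{proof}

\section{Criteria for finite susceptibility}\label{sec:crit}

Draw a Poisson process of individuals with intensity $\nu$. Let $\mathcal C(v)$ consist of $v$ and the cells joined to it by chains of overlapping supports.

\begin{thm}\label{crit}
The susceptibility is finite in each of the following cases.
\begin{itemize}
\item[(i)] The interaction is a repulsive pair interaction, and
\[
\alpha:=\sup_\ga\frac1{q(\ga)}\int f(\ga,\theta)\,q(\theta)\,\nu(d\theta)<e
\]
for some measurable $q\ge1$ that is bounded on each set $\{|\ga|\le L\}$.
\item[(ii)] The hard-core model, with $\Delta\ge3$ and $\la<\la_c(\Delta)$.
\item[(iii)] The Ising model in any field, with $(\Delta-1)\tanh|\beta|<1$.
\item[(iv)] The Ising model in any field, with $\beta\ge0$ and $\sup_v\sum_w\langle s_vs_w\rangle_\beta<\infty$. Here $\langle\cdot\rangle_\beta$ is the free state in zero field.
\item[(v)] Any interaction, if $\sup_v\E|\mathcal C(v)|<\infty$. This holds for every one-dimensional loss network with $\E Y^2<\infty$.
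\end{itemize}
In (ii) and (iii) the bound on $\chi$ is uniform over graphs of maximum degree $\Delta$. For the hard-core model on the $\Delta$-regular tree, $\chi=\infty$ when $\la\ge\la_c(\Delta)$. Consequently the constant $e$ in (i) cannot be increased.
\end{thm}

The proof is in the Appendix. Its estimates adapt known arguments for decay of correlations, which are credited there. Theorem \ref{main} turns them into algorithms.

\paragraph*{Contours and random clusters}
Since $f\le I$, we have $\alpha\le\alpha_q$. Case (i) thus admits weights $e$ times larger than \eqref{ffg} does, with the usual choices of $q$.

\paragraph*{Hard-core and Ising models}
Cases (ii) and (iii) give exact samples of any $k$ sites in mean time $O(k)$, under any pinning, on finite or infinite graphs. Chen, Chen, Liu and Zhang (2026) show that such a sampler for the hard-core model yields approximate counting in subquadratic time. Their reduction therefore applies for every $\la<\la_c(\Delta)$. On a transitive graph the sum in (iv) is finite for all $\beta<\beta_c$ (Duminil-Copin and Tassion, 2016).

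\paragraph*{Loss networks}
The best condition quoted by FFG, due to Mari\'c, is $\kappa(\sqrt{\E Y^2}+\E Y)<1$. Case (v) needs the same moment and no restriction on $\kappa$.

\paragraph*{Hard spheres}
Consider a repulsive pair interaction of finite range in $\R^d$, with $\nu=\la\,dx$. G\"obel et al.\ (2026) define a spectral threshold $\la_{\rm spec}$ and prove the following for $\la<\la_{\rm spec}$. Uniformly in the volume and in the activity function below $\la$, adding a point at $x$ changes the law in a region $U$ by at most $C\,{\rm vol}(U)\,e^{-c\,{\rm dist}(x,U)}$ in total variation. Taking for $U$ the interaction ball around $y$ gives $|J_\si(x,y)|\le C'e^{-c|x-y|}$, so $\chi<\infty$. Hence infinite-volume windows can be sampled in linear mean time up to $\la_{\rm spec}$. For hard disks this is about $7.56$ times the activity permitted by \eqref{ffg}.

\section{Perfect simulation of Gibbs measures}\label{sec:alg}

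Assume $\chi<\infty$. Take $r$ and $b$ as in Section \ref{sec:local}, put $N=\lceil128A^2b^2\rceil$, and fix $L$ with $\eps(L)\le1/8$. An individual is \emph{small} if its size is at most $L$, and \emph{large} otherwise. In this section $M$ denotes the function behind the tests, so that the target state is $(1,0)$.

An \emph{experiment} is a random procedure that either fails or succeeds and returns a value. We use one external tool.

\begin{lem}[Boosting]\label{boost}
Let $c>0$, and suppose that an experiment succeeds with an unknown probability $\pi\le1/(2c)$. From independent repetitions one can build an experiment that succeeds with probability $c\pi$ and has the same law given success. The mean number of repetitions is at most $20\max(c,1)$.
\end{lem}

\begin{proof}
For $c\le1$, run the experiment with probability $c$. For $c>1$ and $c\pi\le1-\delta$, Theorem 1 of Huber (2016) produces a Bernoulli variable of mean $c\pi$ from at most $9.5\,c/\delta$ flips of a $\pi$-coin on average. His algorithm does a bounded amount of work per flip. Take $\delta=1/2$. If the variable equals $1$, repeat the experiment until it succeeds. This adds at most $c\pi/\pi=c$ repetitions on average.
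\end{proof}

We switch on the individuals in order of increasing size. For $\tau\in[0,\infty]$ let
\[
c_\tau(\theta)=\min\{1,(\tau-|\theta|+1)^+\},
\]
so that $c_0=0$ and $c_\infty=1$. A state \emph{has level $\tau$} if $a\le c_\tau$. For such a state and $0<s<\tau$, put
\[
\si^s=(\min(a,c_s),\xi),\qquad h_s(\theta)=\one\{|\theta|=\lceil s\rceil,\ a(\theta)>c_s(\theta)\}.
\]
Then $\si^s$ has level $s$, and in finite volume \eqref{der} gives
\begin{equation}\label{expo}
p_\si(\ga)=M(\ga|\xi)\,\exp\int_0^\tau ds\int J_{\si^s}(\ga,\theta)\,h_s(\theta)\,\nu(d\theta).
\end{equation}

The central procedure is $\Coin(\si,\ga,\tau)$. For $\si$ of level $\tau$ it is meant to return a Bernoulli variable of mean $p_\si(\ga)/2$. The factor $1/2$ leaves room for boosting. The procedures below call one another, always with fresh randomness. A draw from a subprobability yields nothing with the missing probability.

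\paragraph*{Algorithm to reveal a window}
$\Reveal(\si,W,t,\tau)$ runs the process of Lemma \ref{reveal} up to time $t$.
\begin{enumerate}
\item Draw a Poisson process of intensity $2\nu(d\theta)\,dt'$ on $\G_W\times[0,t]$. Start from the empty configuration.
\item Visit the points $(\theta,t')$ in increasing order of $t'$. If $e_{t'}(\theta)=1$, call $\Coin(\si_{t'-},\theta,\tau)$, and add $\theta$ if the answer is $1$.
\end{enumerate}

\paragraph*{Algorithm for one step of the walk}
The input is $(\si,\ga,s)$, with $\si+\ga$ a state of level $s$. Put $\ell=\lceil s\rceil$. A \emph{trial} is the following experiment, in the notation of Lemma \ref{ident}.
\begin{enumerate}
\item Draw $t$ uniformly in $[0,1]$, and $\om$ from the subprobability $|\om|\one\{|\om|\le\ell\}\nu(d\om)/(Ab|\ga|)$ on $\G_{\partial\ga}$. Fail if nothing is drawn or if $e_t(\om)=0$.
\item Obtain $\si_t$ from $\Reveal(\si+\ga,\partial\ga,t,s)$.
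\item Let $\hat d$ be the average of $N$ calls of $\Coin(\si_t+\ga,\om,s)$ minus the average of $N$ calls of $\Coin(\si_t,\om,s)$.
\item With probability $|\hat d|$, succeed and return $({\rm sgn}\,\hat d,\si_t,\om)$. Otherwise fail.
\end{enumerate}
A \emph{step} is a trial boosted by the factor $4Ab$.

\paragraph*{Algorithm to estimate an influence}
$\Walk(\si,\ga,s,h)$ returns a value in $\{-1,0,1\}$. Here $h$ is the indicator of a set of individuals of size $\ell=\lceil s\rceil$. Choose one of the following moves by a fair coin.
\begin{enumerate}
\item Draw $\theta$ from the subprobability $\one\{|\theta|=\ell\}\nu(d\theta)/(n_\ell b|\ga|)$ on $\G_{B\ga}$. Return $0$ if nothing is drawn or if $h(\theta)=0$. Otherwise obtain $\si_1$ from $\Reveal(\si+\ga,\partial\ga,1,s)$, and return
\[
\Coin(\si_1+\ga,\theta,s)-\Coin(\si_1,\theta,s).
\]
\item Make a step from $(\si,\ga,s)$. Return $0$ if it fails. If it gives $(z,\si',\om)$, return $z\cdot\Walk(\si',\om,s,h)$.
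\end{enumerate}

\paragraph*{Algorithm for the coin}
If $\ga$ is large, obtain $\eta_1$ from $\Reveal(\si,\bar\ga,1,\tau)$. Return the product of a test of $(\ga,\xi+\eta_1)$ and a fair bit.

If $\ga$ is small, put $m(s)=4b|\ga|n_{\lceil s\rceil}$ and $\bar m=\int_0^\tau m(s)\,ds\le4bLA$. Consider the following experiment.
\begin{enumerate}
\item Test $(\ga,\xi)$, and fail if the answer is $0$.
\item Draw a Poisson process of intensity $2m(s)\,ds$ on $[0,\tau]$. At each of its points $s$, compute $X_s=\Walk(\si^s,\ga,s,h_s)$ and fail with probability $(1-X_s)/2$.
\item If no failure has occurred, succeed.
\end{enumerate}
Boost this experiment by the factor $e^{\bar m}/2$, and return the indicator of success.

\paragraph*{Algorithm to simulate a finite window}
Return $\Reveal((1,0),W,1,\infty)$.

\medskip
Two remarks concern the implementation. To draw from $\nu$ on $\G_W$, draw individuals cell by cell and retain each $\theta$ with probability $1/|\bar\theta\cap W|$. Next, every activity that occurs has the form $\min\{c_s(\theta),\min_{v\in\bar\theta}t_v\}$. The numbers $t_v$ and the boundary condition can therefore be stored cell by cell and restored on return. A walk remembers the values it overwrites, which lets it evaluate $h_s$. Thus handling $\theta$ takes $O(|\theta|)$ operations at any depth of the recursion.

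\section{Errors due to user impatience}\label{sec:err}

Let $T$ be the running time. A user who discards runs with $T>S$ changes the law of the output by at most $\P(T>S)\le C|W|/S$ in total variation. Such a cutoff also excludes all individuals of size greater than $S$. FFG close their paper with the hope that this bias can be removed. For local schemes it cannot, even in the simplest model. We assume only that each test takes at least one unit of time.

\begin{prop}
Consider the hard-core model on $\Z$, with $\la>0$, in the states $(s,0)$, $0<s<1$. No almost surely terminating local scheme has an output whose law given $T\le n$ is the Gibbs marginal for all $s$ and $n$ with $\P_s(T\le n)>0$.
\end{prop}

\begin{proof}
Every test succeeds with probability $s$ or $0$. So $\P_s(T\le n)$ and $\P_s(T\le n,\ 0\text{ is occupied})$ are polynomials in $s$, and the first is nonzero for some $n$. If there were no bias, the density of the gas would agree with a rational function of $s$ at all but finitely many points. But the transfer matrix gives the density $\frac12\bigl(1-(1+4\la s)^{-1/2}\bigr)$.
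\end{proof}

\section{Conclusion}

The range of local perfect simulation at linear cost is decided by the susceptibility. Any proof of a uniform integrable bound on pair correlations now yields an exact sampler for the infinite-volume measure.

The result has limitations. The constant $C$ given by the proof is a tower of exponentials in $\chi$, so the clan of ancestors remains the practical choice where it applies. We bound only the mean of the running time. We use cells and connected supports, which all the types of example in FFG admit, but which exclude pair potentials of infinite range. Finally, the converse concerns schemes that work in all states at linear mean cost. When $\chi=\infty$ it does not exclude schemes of infinite mean cost, or schemes designed for a single state.

\appendix
\section{Proofs}

\paragraph*{Proof of Lemma \ref{decay}}
We may assume that $\xi+\ga$ is allowed.

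(i) Let $a_t=a(1-t\one_{\G_{\bar\ga}})$. For $\theta\notin\G_{\bar\ga}$, locality gives $p_{(a_1,\xi+\ga)}(\theta)=p_{(a_1,\xi)}(\theta)$. Integrating \eqref{der} for both boundary conditions,
\[
|J_\si(\ga,\theta)|\le\int_0^1dt\int_{\G_{\bar\ga}}\bigl(|u_{(a_t,\xi)}(\om,\theta)|+|u_{(a_t,\xi+\ga)}(\om,\theta)|\bigr)\,\nu(d\om).
\]
These $\theta$ contribute at most $2\chi A|\ga|$. The others contribute at most $A|\ga|$, since $|J|\le1$.

(ii) Suppose that $w\ge0$ satisfies $\int|J_\si(\om,\theta)|w(\theta)\nu(d\theta)\le k|\om|$ for all finite $\si$ and all $\om$. Subconfigurations of allowed configurations are allowed, so we may add individuals one at a time. This gives
\begin{equation}\label{tele}
\int|p_{(a,\xi+\zeta)}-p_{(a,\xi+\zeta')}|\,w\,d\nu\le k\,\|\zeta+\zeta'\|
\end{equation}
whenever $\xi+\zeta$ and $\xi+\zeta'$ are allowed.

Reveal all of $V$ in the states $\si$ and $\si+\ga$, with births occurring jointly at the minimum of the two rates. This couples samples $\eta$ of $\mu_\si$ and $\eta'$ of $\mu_{\si+\ga}$. Let $D_t$ consist of the individuals born by time $t$ in only one of the two processes, and let $y(t)=|\ga|+\E\|D_t\|$. By (i) and \eqref{tele}, $y'\le Ky$. Hence $y(t)\le e^K|\ga|$.

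Fix an integer $L'$. The values $M(\theta|\xi+\eta)$ and $M(\theta|\xi+\ga+\eta')$ differ only if $\bar\theta$ meets a support in $\ga+D_1$. Therefore
\begin{equation}\label{large}
\int_{|\theta|>L'}|J_\si(\ga,\theta)|\,|\theta|\,\nu(d\theta)\le\eps(L')\,e^K|\ga| .
\end{equation}
This holds for all finite states and all $\ga$, so it can be used in \eqref{tele}. It follows that the members of $D_1$ of size greater than $L'$ have mean total size at most $\eps(L')e^K\int_0^1y(t)\,dt\le\eps(L')e^{2K}|\ga|$.

An individual of size at most $L'$ belongs to at most $L'$ of the sets $S_j=S_j(\ga)$. So for each integer $R$ there is $j\in\{1,\dots,R\}$ with
\[
\E\bigl\|D_1|_{S_j}\bigr\|\le\delta\,|\ga|,\qquad \delta:=L'e^K/R+\eps(L')e^{2K}.
\]
Let $\zeta,\zeta'$ be the restrictions of $\eta,\eta'$ to $S_j$, and let $a'=a\one_{\G\setminus S_j}$. For outer $\theta$, Lemma \ref{reveal} and \eqref{screen} give
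\[
J_\si(\ga,\theta)=\E\bigl[p_{(a',\xi+\zeta')}(\theta)-p_{(a',\xi+\zeta)}(\theta)\bigr].
\]
By \eqref{tele}, applied after moving the common births into the boundary condition, the outer individuals contribute at most $K\delta|\ga|$ to $\int|J_\si(\ga,\theta)||\theta|\nu(d\theta)$.

Take $r=R+L'$. Every member of $S_r$ is outer or has size greater than $L'$. By \eqref{large}, the integral in (ii) is at most $(K\delta+\eps(L')e^K)|\ga|$. Choose $L'$ and then $R$ so that this is at most $|\ga|/8$. \qed

\paragraph*{Proof of Theorem \ref{main}: sufficiency}
First fix a finite target state $\si^0=(a^0,\xi^0)$ and replace $M$ by $M_{\si^0}$. This is again an interaction. Its truncated correlation in the state $(a,\xi)$ is $a^0(\ga)a^0(\theta)u_{(aa^0,\xi^0+\xi)}(\ga,\theta)$, so its susceptibility is at most $\chi$. It vanishes outside some $\G^\Lambda$, so every state may be treated as finite. All constants below depend only on $\Delta$, $(n_\ell)$ and the bound for $\chi$.

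The \emph{children} of a call of $\Coin$ are the calls of $\Coin$ that it makes through $\Reveal$, the trials and $\Walk$. In Steps 1 and 2 we suppose that the children are answered by \emph{ideal coins}, that is, by fresh Bernoulli variables with the intended means.

\medskip\noindent\emph{Step 1: the output of a call is correct.}
$\Reveal$ generates births at the rate required in Lemma \ref{reveal}. This settles the case of a large individual.

Consider next a trial. For bounded $F$, in the notation of Lemma \ref{ident}, put
\[
QF(\si,\ga)=\int_0^1dt\ \E\int e_t(\om)\,J_{\si_t}(\ga,\om)\,\frac{|\om|}{|\ga|}\,F(\si_t,\om)\,\nu(d\om).
\]
By Lemma \ref{decay}(ii), the signed kernel $Q$ has total variation at most $1/8$. Since $\si$ has level $s$, the condition $e_t(\om)=1$ forces $|\om|\le\ell$. Given $\si_t$ and $\om$, the variable $\hat d$ has mean $J_{\si_t}(\ga,\om)/2$ and variance at most $1/(2N)$. Hence the output $(z,\si',\om)$ of a trial satisfies
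\[
\E[zF(\si',\om);\text{ success}]=\frac{QF(\si,\ga)}{2Ab},\qquad
\P(\text{success})\le\frac1{16Ab}+\frac1{\sqrt{2N}}\le\frac1{8Ab}.
\]
Lemma \ref{boost} applies, and for a step we get $\E[zF(\si',\om);\text{ success}]=2QF(\si,\ga)$. On success $\si'+\om$ is allowed, because otherwise all the coins would be $0$.

Now fix $s$ and $h$, with $n_\ell>0$, and define
\[
H(\si,\ga)=\frac1{n_\ell|\ga|}\int J_\si(\ga,\theta)h(\theta)\,\nu(d\theta),\qquad H_0(\si,\ga)=\E\,H(\si_1,\ga).
\]
The function $H$ is bounded by Lemma \ref{decay}(i), and \eqref{renew} reads $H=H_0+QH$. Thus $H=\sum_{n\ge0}Q^nH_0$. The first move of $\Walk$ has mean $H_0/(2b)$, by the last assertion of Lemma \ref{ident}. Summing over the number of steps, $\Walk$ has mean
\[
\sum_{n\ge0}\frac12\Bigl(\frac12\cdot2Q\Bigr)^n\frac{H_0}{2b}=\frac{H}{4b}.
\]
In the experiment for a small $\ga$ we therefore have $m(s)\,\E X_s=\int J_{\si^s}(\ga,\theta)h_s(\theta)\nu(d\theta)$. The walks are run only after a successful test, so $\xi+\ga$ is allowed. The points that cause a failure form a Poisson process of intensity $m(s)(1-\E X_s)\,ds$. By \eqref{expo}, the experiment succeeds with probability
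\[
M(\ga|\xi)\exp\Bigl(-\int_0^\tau m(s)(1-\E X_s)\,ds\Bigr)=e^{-\bar m}p_\si(\ga).
\]
Boosting by $e^{\bar m}/2$ is permitted and gives $p_\si(\ga)/2$.

\medskip\noindent\emph{Step 2: the children weigh half as much as their parent.}
Put $\Theta(\tau)=\int_0^\tau\lceil s\rceil n_{\lceil s\rceil}\,ds\le A$. With a constant $\vartheta$ to be chosen, give $\Coin(\si,\ga,\tau)$ the \emph{weight}
\[
|\ga|\,e^{\vartheta\Theta(\tau)}\ \text{ if $\ga$ is small},\qquad 8A\,|\ga|\,e^{\vartheta\Theta(\tau)}\ \text{ if $\ga$ is large}.
\]
The children of a large call have level $\tau$. The small ones have mean total size at most $2A|\ga|$, and the large ones at most $2\eps(L)|\ga|\le|\ga|/4$. Their mean total weight is at most $4A|\ga|e^{\vartheta\Theta(\tau)}$, which is half that of the parent.

Consider a small call, and one of its walks at level $s$, with $\ell=\lceil s\rceil$. Every individual that the walk visits has size at most $L\ell$. The mean number of moves is at most $2$, and a step uses at most $80Ab$ trials on average. A trial or a final move calls $\Coin$ on individuals of mean total size at most $2AbL\ell+2N\ell$, all at level $s$. By Wald's identity, the walk creates children of mean total size $O(\ell)$.

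Walks are started with intensity $2m(s)\le8bLn_{\lceil s\rceil}$, and the mean number of experiments is bounded. So, for a constant $c$ that does not depend on $\vartheta$, the children have mean total weight at most
\[
c\int_0^\tau\Theta'(s)\,e^{\vartheta\Theta(s)}\,ds\le\frac c\vartheta\,e^{\vartheta\Theta(\tau)}.
\]
Take $\vartheta=2c$. The same count shows that the mean work done by any call, excluding the work inside its children, is $O(|\ga|)$.

\medskip\noindent\emph{Step 3: removing the ideal coins.}
Run the scheme, but answer the calls of generation $n$ by ideal coins. The calls made by the initial $\Reveal$ form generation $0$. By Step 1 and downward induction on the generation, every call terminates and returns a variable with the intended mean, conditionally on all that happened before it. The output therefore has the correct law.

Generation $0$ has mean total weight at most $c'|W|$. By Step 2, generation $j\le n$ has mean total weight at most $2^{-j}c'|W|$. Weights are at least $1$, so generation $n$ is nonempty with probability at most $2^{-n}c'|W|$. When it is empty, the run coincides with that of the true scheme. Letting $n\to\infty$, the true scheme terminates almost surely and has the correct output. By Fatou's lemma its mean running time is at most $C|W|$, with $C$ independent of $\si^0$.

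\medskip\noindent\emph{Step 4: infinite volume.}
Let $\si=(a,\xi)$ be any state, and let finite sets $\Lambda$ increase to $V$. Run the scheme for $\si$ and for $(a^\Lambda,\xi)$ with the same random numbers. Any finite initial part of the first run is also an initial part of the second, once $\Lambda$ is large. By Fatou's lemma, the run for $\si$ has mean time at most $C|W|$. The two outputs then agree for large $\Lambda$.

So the measures $\mu_{(a^\Lambda,\xi)}$ converge in total variation on every $\G_W$, and the limits are the output laws. These are consistent and define a law on configurations. It is a Gibbs measure, because each conditional law in the definition depends only on the individuals in a finite window.

Conversely, let $\eta$ have any Gibbs law for $\si$, independently of the random numbers, and let $\eta'$ be its part outside $\G^\Lambda$. Add to the output of the run for $(a^\Lambda,\xi+\eta')$ the restriction of $\eta'$ to $\G_W$. The sum is distributed as the restriction of $\eta$ to $\G_W$. The run for $\si$ tests finitely many individuals, and only finitely many members of $\eta$ meet their supports or $W$. Hence, almost surely, the sum equals the output for $\si$ once $\Lambda$ is large. This proves uniqueness.

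\paragraph*{Proof of Theorem \ref{main}: necessity}
Assume (ii). Fix $\ga$, $\xi$ and a finite $\Lambda$. Suppose first that $a$ vanishes outside $\G^\Lambda$ and takes values in $[\delta,1-\delta]$ on it, for some $\delta>0$. Put
\[
h(\theta)=|\theta|\,{\rm sgn}\,u_{(a,\xi)}(\ga,\theta)\,\one_{\G^\Lambda}(\theta).
\]
This function is bounded, so $a+sh$ is an activity for small $s>0$. Run the scheme on the window $\bar\ga$ for $(a,\xi)$ and for $(a+sh,\xi)$, with the same random numbers. As long as the runs agree, a test of $\theta$ separates them with probability at most $s|\theta|$. So they separate with probability at most $sC|\ga|$.

In each state, $p(\ga)$ is the mean of $M(\ga|\xi+\text{output})$. Hence $|p_{(a+sh,\xi)}(\ga)-p_{(a,\xi)}(\ga)|\le sC|\ga|$. By \eqref{der},
\[
\int_{\G^\Lambda}|u_{(a,\xi)}(\ga,\theta)|\,|\theta|\,\nu(d\theta)\le C|\ga|.
\]
For any $a$ vanishing outside $\G^\Lambda$, apply this to $\delta\one_{\G^\Lambda}+(1-2\delta)a$ and let $\delta\to0$. Then let $\Lambda$ increase to $V$. We obtain $\chi\le C$. \qed

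\paragraph*{Proof of Theorem \ref{crit}(i)}
We use a form of the integral recursion and the square-root contraction of Michelen and Perkins (2021, 2023). A boundary condition can be absorbed into $a$, and it then multiplies $J(\ga,\theta)$ by $M(\theta|\xi)\le1$. So take $\xi=0$ and omit it. Given $(a,\ga)$, put $a_t=a(1-tf(\ga,\cdot))$ and define a positive kernel by
\[
kF(a,\ga)=\int_0^1dt\int f(\ga,\om)\,a(\om)\,p_{a_t}(\om)\,F(a_t,\om)\,\nu(d\om).
\]
By \eqref{der}, $p_a(\ga)=Z(a_1)/Z(a)=e^{-k1}$, so $p\cdot k1\le1/e$. The Cauchy--Schwarz inequality gives
\[
p\,(k^n1)^2\le p\cdot k1\cdot k\bigl[(k^{n-1}1)^2\bigr]\le\frac1e\int_0^1dt\int f(\ga,\om)\,\bigl[p\,(k^{n-1}1)^2\bigr](a_t,\om)\,\nu(d\om).
\]
By induction, $p\,(k^n1)^2\le(\alpha/e)^nq(\ga)$. For small $\ga$ we have $p\ge e^{-AL}$, and $q$ is bounded. Hence, with $U=\sum_{n\ge0}k^n$, the function $U1$ is bounded on small individuals, say by $B$.

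Let $\varsigma(a,\ga)=|\ga|$. Split $k=k_<+k_>$ according to whether $\om$ is small or large, and put $U_>=\sum_{n\ge0}k_>^n$. By \eqref{H}, $k1\le A\varsigma$ and $k_>\varsigma\le\varsigma/8$, so $U_>\varsigma\le2\varsigma$. Decomposing at the first and at the last small individual,
\[
U=U_>+U_>k_<U=U_>+Uk_<U_> .
\]
The first identity gives $U1\le2(1+AB)\varsigma$. The second gives $U\varsigma\le2\varsigma+2L\,U1$. So $U\varsigma\le C\varsigma$.

Finally, $J_a(\ga,\theta)=(1-f(\ga,\theta))p_{a_1}(\theta)-p_a(\theta)$. By \eqref{der} and the symmetry of $u$, the difference $p_a(\theta)-p_{a_1}(\theta)$ is the result of applying $k$ to the function $(a,\om)\mapsto J_a(\om,\theta)$. Thus $\Phi(a,\ga)=\int|J_a(\ga,\theta)||\theta|\nu(d\theta)$ satisfies $\Phi\le A\varsigma+k\Phi$. If $a$ vanishes outside $\G^\Lambda$, then $\Phi(a,\om)\le A|\Lambda|$ for $\om\in\G^\Lambda$, so $k^n\Phi\le A|\Lambda|k^n1\to0$. Iterating, $\Phi\le AU\varsigma\le AC\varsigma$.

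\paragraph*{Proof of Theorem \ref{crit}(ii) and (iii)}
We differentiate the recursion of Weitz (2006); compare Chen, Liu and Vigoda (2020). Constants depend only on $\la$, $g$ and $\Delta$. A finite state amounts to deleting the sites of $\xi$ and giving bounded activities $\la_v$ to the others, only finitely many being positive. For $g=0$ we have $\la_v\le\la$.

Let $r_v\le\bar g^{\,\Delta}$ be the mean of $g^{\#\{\text{occupied neighbours of }v\}}$ in the gas with $v$ deleted. Then $p_\si(v)=M(v|\xi)\,r_v/(1+\la_vr_v)$. By \eqref{der}, it suffices to bound $\sum_w|\partial\log r_v/\partial\la_w|$.

Let $w_1,w_2,\dots$ be the neighbours of $v$. Multiplying their activities by $g$ one at a time gives
\[
r_v=\prod_i\frac{1+gR_i}{1+R_i},\qquad R_i=\la_{w_i}r_i .
\]
Here $r_i$ is the analogue of $r_v$ at $w_i$, in the gas where $v$ is deleted and the activities of $w_1,\dots,w_{i-1}$ are multiplied by $g$. Iteration produces a tree in which every node except the root has at most $d=\Delta-1$ children. Along a branch, each activity is multiplied by $g$ at most $\Delta$ times. By the chain rule,
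\[
\sum_w\Bigl|\frac{\partial\log r_v}{\partial\la_w}\Bigr|\le C\sum_{n\ge0}W_n(v),\qquad
W_0=1,\quad W_n(v)=\sum_i\frac{|g-1|R_i}{(1+R_i)(1+gR_i)}\,W_{n-1}(i).
\]
For $g=e^{4\beta}$ each coefficient is at most $\tanh|\beta|$. This proves (iii).

For $g=0$ the coefficient is $P_i=R_i/(1+R_i)$, and $r_v=\prod_i(1-P_i)$. At a node $v$ other than the root, let $x=d^{-1}\sum_iP_i$, so that $r_v\le(1-x)^d$. By Cauchy--Schwarz,
\[
P_vW_n(v)^2\le\rho\,\max_iP_iW_{n-1}(i)^2,\qquad \rho=\max_{0\le x\le1}\frac{d^2x\,\la(1-x)^d}{1+\la(1-x)^d}.
\]
The maximum of $(1-x)^d(d^2x-1)$ on $[0,1]$ is attained at $x=1/d$ and equals $1/\la_c(\Delta)$. So $\rho<1$ when $\la<\la_c(\Delta)$. Then $P_vW_n(v)\le\rho^{n/2}$ away from the root, and $W_n\le\Delta\rho^{(n-1)/2}$ at the root. This proves (ii).

\paragraph*{Proof of Theorem \ref{crit}: optimality}
Let $\la\ge\la_c=\la_c(\Delta)$. Inside the $\Delta$-regular tree take a $d$-ary subtree of depth $n$ with root $o$. Give activity $1/(d-1)$ to its leaves, $\la_c$ to its other sites, and $0$ to all remaining sites. Then every $R_i$ equals $1/(d-1)$ and every $P_i$ equals $1/d$. Each of the $d^j$ sites $w$ at depth $j\ge1$ has $|\partial\log r_o/\partial\log\la_w|=d^{-j}$. So $\sum_w|\partial\log r_o/\partial\la_w|\ge n/\la_c$, while $r_o$ does not depend on $n$. Hence $\chi=\infty$. For $\la=\la_c$ and $q=1$, this model has $\alpha=(\Delta+1)\la_c(\Delta)$, which tends to $e$ as $\Delta\to\infty$.

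\paragraph*{Proof of Theorem \ref{crit}(iv)}
A finite state is a ferromagnet on a finite graph, with fields in $[-\infty,\infty]$. Let $\langle\cdot\rangle^\pm$ denote this model with $s_v$ fixed to $\pm1$. Theorem 1.1 of Ding, Song and Sun (2023) implies that $\langle s_z\rangle^+-\langle s_z\rangle^-$ is largest when all other fields vanish. By Griffiths' inequality it is then at most $2\langle s_vs_z\rangle_\beta$.

The state $\si+v$ corresponds to $\langle\cdot\rangle^+$, and $\si$ to a mixture of $\langle\cdot\rangle^+$ and $\langle\cdot\rangle^-$. Couple these two laws monotonically. Since $M(w|\cdot)\in[0,1]$ depends only on the spins at distance at most $1$ from $w$,
\[
|J_\si(v,w)|\le\sum_{z:\ {\rm dist}(z,w)\le1}\langle s_vs_z\rangle_\beta .
\]
Summing over $w$ gives $\chi<\infty$.

\paragraph*{Proof of Theorem \ref{crit}(v)}
This is disagreement percolation (van den Berg and Maes, 1994; Hofer-Temmel and Houdebert, 2019). Reveal $W_0=\bar\ga$ in the states $\si$ and $\si+\ga$ by thinning the same Poisson process of intensity $\nu(d\theta)\,dt$. Let $W_1$ be the union of $W_0$ and the supports of all Poisson individuals in $\G_{W_0}$, kept or not. Reveal $W_1$ in the two resulting states, which uses only points outside $\G_{W_0}$, and continue.

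The sets $W_n$ stabilize at $\mathcal C=\bigcup_{v\in\bar\ga}\mathcal C(v)$. At that stage both activities vanish on $\G_{\mathcal C}$, and the boundary conditions differ only in $\G^{\mathcal C}$. So the two values of $p(\theta)$ agree for $\theta\notin\G_{\mathcal C}$. By Lemma \ref{reveal} each value evolves as a bounded martingale. Hence $|J_\si(\ga,\theta)|\le\P(\theta\in\G_{\mathcal C})$, and $\chi\le A\sup_v\E|\mathcal C(v)|$.

For the loss network, call an integer \emph{free} if no Poisson call covers it. A cluster of cells cannot cross a free integer. The mean number of calls covering both $0$ and $n\ge0$ is $b_n=\kappa\E(Y-n)^+$, and $\sum_nb_n<\infty$. An integer is free with probability $\pi=e^{-b_0}$. Given that $j$ is free, the calls on its two sides are independent, and $j+n$ is free with probability $\pi e^{b_n}$.

Let $\tau$ be the first positive free integer. Decomposing the event that $n$ is free according to $\tau$ gives $\pi=\sum_{j=1}^n\P(\tau=j)\,\pi e^{b_{n-j}}$, that is,
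\[
\P(\tau>n)=\sum_{j=1}^n\P(\tau=j)\,(e^{b_{n-j}}-1).
\]
Summing over $n\ge1$, we get $\E\tau\le1+\sum_{n\ge0}(e^{b_n}-1)<\infty$. The same bound holds to the left, so $\E|\mathcal C(v)|<\infty$. \qed

\end{document}
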